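\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\rO}{\operatorname{O}}
\newcommand{\rU}{\operatorname{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Oe}{(\rO,\mbox{\rm even})}
\newcommand{\Oo}{(\rO,\mbox{\rm odd})}
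\newcommand{\hf}{\tfrac12}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Multiplicity one for cusp forms on classical groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible representation occurs at most once in the space of cusp forms on a symplectic, metaplectic, orthogonal or unitary group over a global function field of odd characteristic. The group need not be quasi-split, and the representation may be arbitrarily ramified, non-generic and non-tempered. The proof is an induction on the size of the group. It uses residues of Eisenstein series, automorphic descent and the doubling method, and no comparison of trace formulas.
\end{abstract}

\maketitle
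\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a global function field of odd characteristic and let $G$ be a classical group over $F$. A cuspidal representation of $G$ has a Galois parameter by V.~Lafforgue \cite{Laf18}, and its local components have standard $\gamma$-factors by the doubling method \cite{LR05,Kak}. These invariants are meant to serve a classification of the cusp forms, and such a classification must say how often a representation occurs. Arthur's conjectures predict that the answer is at most once, except for even special orthogonal groups.

For $\GL_n$ this follows from the Whittaker expansion, which is not available for classical groups. Over number fields, multiplicities are computed with the stable twisted trace formula \cite{Art13,Mok15}. Over function fields, Gaitsgory, V.~Lafforgue and Raskin \cite{GLR26} recently used the geometric Langlands correspondence to attach Arthur parameters to \emph{everywhere unramified} cusp forms. They showed that each parameter accounts for at most one dimension. The preprints \cite{OAI26} announce Arthur parameters at arbitrary level for split semisimple groups, but do not bound multiplicities.

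Our main theorem (Theorem \ref{main}) says that
\begin{itemize}
\item the space of cusp forms is multiplicity free for $\Sp(W)$, $\Mp(W)$, $\rO(V)$, $\rU(V)$, and for $\SO(V)$ with $\dim V$ odd;
\item the multiplicities are at most two for $\SO(V)$ with $\dim V$ even.
\end{itemize}
There is no condition on the space $V$, on the size of the constant field, or on any local component. We do not determine which members of an Arthur packet occur. We also do not treat the residual spectrum or quaternionic unitary groups.

Here is the plan of the proof for orthogonal and unitary groups. Let $M$ be the multiplicity space of a cuspidal representation $\pi$. Some copy of $\pi$ has a non-zero Bessel period against a cuspidal representation $\sigma$ of a smaller group. We embed $M$ in the multiplicity space of $\sigma$ in three steps.
\begin{enumerate}
\item By taking residues of Eisenstein series, we replace $\pi$ by a representation $X$ of a much larger group. The deepest Bessel coefficient of $X$ contains a representation $\Sigma$ whose constant terms lead down to $\sigma$.
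\item On $X$, the composite of two Bessel coefficients can be computed from a constant term, and constant terms treat all copies of $\pi$ alike. This embeds $M$ in the multiplicity space of $\Sigma$.
\item Along the chain from $\Sigma$ to $\sigma$, a constant term which is non-zero on one copy is non-zero on every copy. This brings $M$ down to $\sigma$.
\end{enumerate}
Symplectic and metaplectic groups are then reached by the theta correspondence.

Several ideas come from earlier work over number fields. Automorphic descent and root exchange are due to Ginzburg, Rallis and Soudry \cite{GRS11}. Two descents were composed in \cite{GJS12,Liu13} for special parameters of symplectic groups. We compute the composite by deforming gradings as in \cite{GGS17}, and we use the metaplectic $\SL_2$ as in \cite{JLS16}. The global integral of Sect.~\ref{doubling} is that of \cite{GPSR97,JZ20}; for its relation with doubling, see \cite{GS20}. The relation between the parameters of $\pi$ and $\sigma$ in step (1) is the one predicted in \cite{GGP20}. Enlarging the blocks of an Arthur parameter by residues, and detecting cuspidality by intertwining operators, follow M\oe glin \cite{Moe11}. Lemma \ref{socle} adapts an argument of Kang, Kashiwara, Kim and Oh \cite{KKKO15} for quiver Hecke algebras.

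\section{Settings and notations}

\subsection{Fields and groups}

Let $\A$ be the adele ring of $F$ and $\psi$ a non-trivial character of $\A/F$. Let $E$ be $F$ or a quadratic extension of $F$, and $|\cdot|$ the module of $\A_E$. Let $V$ be a non-degenerate Hermitian space over $E$, with isometry group $G(V)$. There are three cases, $(\rU)$, $\Oe$ and $\Oo$, where the parity is that of $\dim V$. We use the following notations:
\begin{itemize}
\item $N_V=\dim V-1$ in the case $\Oo$, and $N_V=\dim V$ otherwise;
\item $\HH$ is the hyperbolic plane, and $[H]=H(F)\backslash H(\A)$ for a group $H$;
\item for a totally isotropic $Z\subset V$, $P(Z)$ is its stabilizer, with unipotent radical $U(Z)$ and Levi quotient $\GL(Z)\times G(V_Z)$, where $V_Z=Z^\perp/Z$.
\end{itemize}
A parabolic subgroup of $G(V)$ means the stabilizer of an isotropic flag. In particular $\rO(\HH)$ has no cusp forms. Results quoted for connected groups are carried over to $\rO(V)$ by restricting all right translates of a function to $\SO(V)$.

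\subsection{Automorphic forms}

The letter $\tau$ denotes a unitary cuspidal representation of some $\GL_k(\A_E)$. We put $\deg\tau=k$ and $\tau_s=\tau|\det|^s$, and $\tau^*$ is the conjugate dual. For real $x$, we call $x$ the real part of $\tau_x$. Normalized induction is written $\times$ for general linear groups and $\rtimes$ for $G(V)$.

Let $\cA(V)\supset\cA_\cusp(V)$ be the spaces of automorphic forms and cusp forms on $[G(V)]$. Let $\rho=\tau_x$ and $\dim Z=\deg\tau$. For $\varphi\in\cA(V)$, let $c_\rho\varphi$ be the generalized $\rho$-isotypic part of the normalized constant term along $P(Z)$, viewed as a function on the Levi subgroup. For a subrepresentation $X\subset\cA(V)$, let $r_\rho X\subset\cA(V_Z)$ be the span of the functions $c_\rho\varphi(a,\cdot)$ with $\varphi\in X$.

An \emph{exponent} of $X$ is a sequence $(\rho_1,\dots,\rho_j)$ with $r_{\rho_j}\cdots r_{\rho_1}X\neq0$. We call $X$ \emph{negative} if all entries of all its exponents have negative real part. The negative forms make up a space $\cA_-(V)\supset\cA_\cusp(V)$. They are square integrable \cite[I.4.11]{MW95}, so $\cA_-(V)$ is semisimple.

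\subsection{Parameters}

Let $X\subset\cA(V)$ be irreducible. Apply \cite{Laf18} to its cuspidal support, compose with the standard representation, and apply \cite{Laf02}. This gives a unique formal sum $\lambda_X$ of representations $\tau_x$, of total degree $N_V$, which matches the Satake parameters of $X$ almost everywhere. It is stable under $\tau_x\mapsto\tau^*_{-x}$. If $X$ is unitary, it is also stable under $\tau_x\mapsto\tau_{-x}$.

For a formal sum $\lambda$, let $k_\lambda$ be the largest degree of a constituent, and put
\[
\epsilon_\lambda(\tau,x)=(\mbox{multiplicity of }\tau_x)-(\mbox{multiplicity of }\tau_{x+1}).
\]
Put $\tau[d]=\tau_{(d-1)/2}+\tau_{(d-3)/2}+\dots+\tau_{(1-d)/2}$ and $\tau[0]=0$. We call $\lambda$ \emph{discrete} if it is a sum of distinct \emph{blocks} $\tau^i[d_i]$ with $d_i\geq1$ and $\tau^i=(\tau^i)^*$. Then, for $x\geq0$, $\epsilon_\lambda(\tau,x)$ is $1$ if $\tau[2x+1]$ is a block and $0$ otherwise. For discrete $\lambda$ we put
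\[
n(\lambda)=\sum_i\deg\tau^i,\qquad\lambda^-=\sum_i\tau^i[d_i-1].
\]
A block $\tau[d]$ is \emph{free} if no $d_i$ satisfies $d<d_i\leq d+2k_\lambda$.

The Satake parameter of $\lambda+\tau_s+\tau^*_{-s}$ has non-zero derivative at every real $s\neq0$. Hence a Jordan block in the variable $s$ produces a Jordan block for some Hecke operator. Since $\cA_-(V)$ and $\cA_-(V_Z)$ are semisimple, negative forms have no logarithmic terms: $c_\rho\varphi\in\rho\otimes\cA_-(V_Z)$.

\subsection{Results that we quote}

Below, $S$ is a sufficiently large non-empty finite set of places.

\smallskip\noindent
{\bf(F1)} \cite{Laf02}. Each $\tau$ is tempered at every place. On the real axis, $L^S(s,\tau\times\tau'^\vee)$ has a simple pole at $s=1$ if $\tau=\tau'$, and no other pole. Its real zeros lie in $\hf\Z\cap[1-k,\hf]$, where $k=\max(\deg\tau,\deg\tau')$. (This combines the Riemann hypothesis with temperedness at the places in $S$.)

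\smallskip\noindent
{\bf(F2)} \cite{Tad86,MT11}. Consider a unitary unramified representation of $\GL_N$ or of a split orthogonal group. The multiset of real parts of its exponents in the standard representation is a union of strings $\{a+\frac{d-1}2,a+\frac{d-3}2,\dots,a-\frac{d-1}2\}$ with $|a|<1$. Apart from some strings with $a=0$, these come in pairs with equal lengths and opposite centers. For even orthogonal groups, the unpaired strings have odd length.

\smallskip\noindent
{\bf(F3)} \cite{MW95,BL24}. For $X\subset\cA(V)$ and a flat section $f_s$ of $\tau_s\rtimes X$, the Eisenstein series $\cE(f_s)$ and the intertwining operator $M(s,X):\tau_s\rtimes X\to\tau^*_{-s}\rtimes X$ are meromorphic. The parts of the maximal constant terms of $\cE(f_s)$ which are cuspidal on the general linear factor are
\begin{equation}\label{ct}
f_s,\qquad M(s,X)f_s,\qquad\cE\bigl(R(s,\rho)c_\rho f_s\bigr).
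\end{equation}
Here $R(s,\rho):\tau_s\times\rho\to\rho\times\tau_s$ is the intertwining operator, and the last series is induced from $\tau_s\otimes r_\rho X$. For irreducible $X$, the Gindikin--Karpelevich formula reads
\begin{equation}\label{GK}
M(s,X)=\prod_{\tau',y}L^S(s-y,\tau\times\tau'^\vee)^{\epsilon_{\lambda_X}(\tau',y)}\cdot\frac{L^S(2s,\tau,r)}{L^S(2s+1,\tau,r)}\bigotimes_{v\in S}M_v(s,X_v),
\end{equation}
where $r$ is the symmetric square, the exterior square or an Asai representation. The local operators $M_v$ do not vanish at any $s$.

\section{Residues of Eisenstein series}

In this section $X\subset\cA_-(V)$ is irreducible, $\lambda=\lambda_X$ and $\epsilon=\epsilon_\lambda$.

\begin{lem}\label{polar}
Let $s_0>0$, and suppose that $\tau_{s_0-1}$ appears at most $j$ times in each exponent of $X$. Then the coefficient of $(s-s_0)^{-i}$ in $\cE(f_s)$ is negative for $i>j$. If $j=0$, in particular if $s_0\geq1$, a pole at $s_0$ is simple and forces $\tau=\tau^*$.
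\end{lem}

\begin{proof}
Iterate \eqref{ct}. An entry with non-negative real part can only be $\tau_s$. It is reached through a product of operators $R(s,\rho)$, with $\rho$ running through an exponent of $X$. By (F1), each of these is holomorphic at $s_0$, except for a simple pole when $\rho=\tau_{s_0-1}$. This proves the first claim. If $j=0$, a multiple pole would give a Jordan block for a Hecke operator on negative forms. Finally, the residue is unitary with parameter $\lambda+\tau_{s_0}+\tau^*_{-s_0}$, so $\tau=\tau^*$.
\end{proof}

\begin{lem}\label{pole}
Let $x\geq0$ and $\epsilon(\tau,x)>0$. Suppose that $\epsilon(\tau',y)=0$ whenever $y-x\in\hf\Z\cap(0,k_\lambda]$. Then $M(s,X)$ has a pole of order at least $\epsilon(\tau,x)$ at $s=x+1$.
\end{lem}

\begin{proof}
By (F1), no factor of \eqref{GK} vanishes there.
\end{proof}

\begin{prop}\label{disc}
\begin{enumerate}
\item $\lambda$ is discrete. In the case $\Oe$, $n(\lambda)$ is even.
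\item Let $\tau[d]$ be a free block and $s_0=(d+1)/2$. Then the space of residues of $\cE(f_s)$ at $s_0$ has an irreducible summand $X'$ with $r_{\tau_{-s_0}}X'=X$. Its parameter is obtained by replacing $\tau[d]$ with $\tau[d+2]$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\lambda$ contains $\tau_x$ with $x\notin\hf\Z$, and take $x$ maximal. By Lemma \ref{pole}, $M(s,X)$ has a pole at $x+1$. So does $\cE(f_s)$ for some $f_s$, by \eqref{ct}, because $\tau^*_{-x-1}$ is not in $\lambda$. Replace $X$ by a summand of the residue and repeat. Eventually all real parts larger than $x-2$ are congruent to $x$ modulo $\Z$. But in (F2), the partner of the string ending at $x$ ends at a number larger than $x-2$ and congruent to $-x$. This is a contradiction.

So all real parts are half-integers. A pair of strings with centers $\pm\hf$ can be rearranged into strings with center $0$. Therefore every irreducible negative representation satisfies
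\begin{equation}\label{pos}
\sum_\tau\epsilon(\tau,x)\deg\tau\geq0\qquad(x\geq0).
\end{equation}

Now let $(\tau,x)$ be as in Lemma \ref{pole}. Then $r_{\tau^*_{-x-1}}X=0$, since its constituents would violate \eqref{pos} at $x+1$. Thus the pole of $M(s,X)$ is not cancelled in \eqref{ct}. Lemma \ref{polar} gives $\epsilon(\tau,x)=1$ and $\tau=\tau^*$, and some summand $X'$ of the residue has $r_{\tau_{-x-1}}X'=X$. On non-negative real parts, passing from $X$ to $X'$ moves a unit mass of $\epsilon$ from $(\tau,x)$ to $(\tau,x+1)$. This proves (2).

For (1), take the largest $x$ with $\epsilon(\cdot,x)\neq0$. Move its positive masses, one at a time, to very large positions, each far below the previous one. By \eqref{pos}, nothing remains at $x$. Continue with the next $x\geq0$. It follows that the original $\epsilon(\tau,x)$ is $0$ or $1$ for $x\geq0$, and is $0$ unless $\tau=\tau^*$. Hence $\lambda$ is discrete.

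At the end of this process, the lengths of the blocks are far apart and have kept their parities. In the case $\Oe$, (F2) then shows that $\deg\tau^i$ is even when $d_i$ is even. Since $\sum d_i\deg\tau^i=\dim V$ is even, so is $n(\lambda)$.
\end{proof}

From now on we write $n(X)=n(\lambda_X)$.

\section{Statement of the main theorem}

\subsection{Main theorem}

\begin{thm}[Main]\label{main}
Let $F$ be a global function field of odd characteristic. Let $G$ be one of $\rO(V)$, $\rU(V)$, $\Sp(W)$, $\Mp(W)$, or $\SO(V)$ with $\dim V$ odd. Then every irreducible admissible representation $\pi$ of $G(\A)$, genuine if $G=\Mp(W)$, satisfies
\[
\dim\Hom_{G(\A)}(\pi,\cA_\cusp(G))\leq1.
\]
For $G=\SO(V)$ with $\dim V\geq4$ even, this dimension is at most $2$.
\end{thm}

In the rest of this section we state the four propositions on which the proof rests.

\subsection{Bessel coefficients}

Write $V=B\oplus V'$, where $B$ has a basis $y_1,\dots,y_\ell,e,y_\ell^*,\dots,y_1^*$. Here the $(y_i,y_i^*)$ are mutually orthogonal hyperbolic pairs, and $e$ is anisotropic and orthogonal to them. Put $y_{\ell+1}=e$, and let $Y_i$ be the span of $y_1,\dots,y_i$. Let $U_\ell$ be the unipotent radical of the stabilizer of $Y_1\subset\dots\subset Y_\ell$, and put $\psi_\ell(u)=\psi(\Tr_{E/F}\sum_i\la y_i^*,uy_{i+1}\ra)$. The Bessel coefficient, or descent, of depth $\ell$ is
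\[
D\varphi(h)=\int_{[U_\ell]}\varphi(uh)\psi_\ell(u)^{-1}\,du\qquad(h\in G(V')(\A)).
\]
We keep the letter $D$ when hyperbolic planes are added to or removed from $V'$. On $V\oplus\HH^k$ there is also the coefficient of depth $\ell+k$ with the same $e$ and $V'$. We denote it by $D^+$.

\begin{prop}\label{RS}
Let $X\subset\cA(V)$ be a subrepresentation, let $\sigma\subset\cA_\cusp(V')$ be irreducible, and let $f_s$ denote sections of $\tau_s\rtimes X$.
\begin{enumerate}
\item If $DX\perp\sigma$, then $D^+\cE(f_s)\perp\sigma$.
\item If $X$ is irreducible and $DX\not\perp\sigma$, then there are $f_s$ and $\phi\in\sigma$ with
\[
\la D^+\cE(f_s),\phi\ra=\eta(s)\frac{L^S(s+\hf,\tau\times\lambda_\sigma^\vee)}{L^S(s+1,\tau\times\lambda_X^\vee)},
\]
where $\eta$ is holomorphic and non-zero for $\Re s>0$.
\end{enumerate}
\end{prop}

For irreducible negative $X$, we say that $D$ is \emph{full} if $N_V-N_{V'}=n(X)$.

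\begin{prop}\label{desc}
Let $X\subset\cA_-(V)$ be irreducible.
\begin{enumerate}
\item If $DX\neq0$, then $N_V-N_{V'}\leq n(X)$.
\item If $D$ is full, then $DX\subset\cA_-(V')$ and $r_{\tau_{x+1/2}}DX=Dr_{\tau_x}X$ for all $\tau_x$. The same holds for iterated constant terms.
\item If $X$ is cuspidal and all deeper coefficients vanish on $X$, then $DX$ is cuspidal.
\end{enumerate}
\end{prop}

\subsection{Uniform families}

Fix an irreducible representation $\pi$ of some $G(V_0)(\A)$, and put $M=\Hom(\pi,\cA_\cusp(V_0))$. A linear map $m\mapsto\varphi_m$ from $M$ to $\cA(V)$ is \emph{uniform} if the following holds. Each cuspidal component of $\varphi_m$ either vanishes for all $m$, or lives on a Levi subgroup $L\times G(V_0)$, with $L$ a product of general linear groups, and equals $(1\otimes m)\xi$. Here $\xi$ is independent of $m$ and lies in the representation induced from $\cA(L)\otimes\pi$.

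A form is determined by its cuspidal components. Thus
\begin{equation}\label{unif}
\mbox{a uniform map is either zero or injective.}
\end{equation}
Right translations preserve uniformity. So does taking a constant term along $P(Z)$ and applying a linear form to the $\GL(Z)$-factor. By \eqref{ct}, so does taking a Laurent coefficient of an Eisenstein series, because intertwining integrals commute with $1\otimes m$.

A \emph{uniform family} is an irreducible representation $X$ with a non-zero linear map $M\to\Hom(X,\cA_-(V))$, written $m\mapsto(u\mapsto u_m)$, such that $m\mapsto u_m$ is uniform for every $u\in X$. Let $X_m$ be the image of $X$. By \eqref{unif}, an irreducible summand of a negative residue formed from one $X_m$ belongs to a uniform family.

An irreducible $\Sigma\subset\cA_-(V')$ is \emph{spread} if it has an exponent of total degree $n(\Sigma)$ whose real parts differ pairwise by more than $2n(\Sigma)$.

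\begin{prop}\label{two}
Let $X$ be a uniform family on $G(V)$ with $n(X)>0$, and let $D$ be full. Let $\Sigma\subset\cA_-(V')$ be spread, with $n(\Sigma)=n(X)$. Then there are a space $V''$ and a linear map $D^\sharp$, from smooth functions on $[G(V')]$ to functions on $[G(V'')]$, such that $D^\sharp\Sigma\neq0$ and $m\mapsto D^\sharp Du_m$ is uniform for every $u\in X$.
\end{prop}

\subsection{Constant terms of different copies}

\begin{prop}\label{rigid}
Let $\Sigma\subset\cY\subset\cA_-(V)$ be subrepresentations, with $\Sigma$ irreducible. Let $\Sigma^-$ be an irreducible summand of $r_{\tau_{-x}}\Sigma$. Assume one of the following:
\begin{enumerate}
\item[(a)] $x\geq1$, and $\tau[2x-1]$ is a free block of $\lambda_{\Sigma^-}$;
\item[(b)] $x=\hf$, and $\tau_{-1/2}$ appears at most once in each exponent of $\cY$;
\item[(c)] $x\geq1$, $\deg\tau=1$, and every exponent of $\Sigma$ has the form $(\tau_{-x},\tau_{-x+1},\dots)$.
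\end{enumerate}
Then $c_{\tau_{-x}}$ induces an injective linear map $\Hom(\Sigma,\cY)\to\Hom(\Sigma^-,r_{\tau_{-x}}\cY)$.
\end{prop}

\section{Proof of the main theorem}

Here we deduce Theorem \ref{main} from the four propositions. They are proved in Sects.~\ref{constant}--\ref{fourier}.

\subsection{Choice of a smaller group}

We first treat $G(V_0)$, by induction on $\dim V_0$. If $\dim V_0\leq1$, the group is abelian. Let $\dim V_0\geq2$ and $M=\Hom(\pi,\cA_\cusp(V_0))\neq0$.

A coefficient of depth $0$ is a restriction, so it is non-zero on every copy of $\pi$. Choose $m_1\in M$ and $D$ with $D(m_1\pi)\neq0$, so that the depth $\ell_0$ is maximal among all such choices. By Proposition \ref{desc}(3), $D(m_1\pi)$ contains an irreducible $\sigma\subset\cA_\cusp(V')$.

\subsection{Making the descent full}\label{makefull}

Let $X$ be a uniform family with $DX_{m_1}\not\perp\sigma$, starting from $X=\pi$. Consider the virtual sum $\nu=\lambda_\sigma-\lambda_X^-$. Its degree is non-negative by Proposition \ref{desc}(1). If $\nu\neq0$, choose $\tau_x$ with positive coefficient in $\nu$ and with $x$ maximal. Then $x\geq0$ by symmetry. If $\lambda_X=\sum\tau^i[d_i]$, the quotient in Proposition \ref{RS}(2) equals
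\[
L^S(s+\hf,\tau\times\nu^\vee)\prod_iL^S\bigl(s+\tfrac{d_i+1}2,\tau\times(\tau^i)^\vee\bigr)^{-1}.
\]
By (F1), it has a pole at $s_0=x+\hf$.

We claim that Lemma \ref{polar} applies with $j=0$. This is clear if $x>0$. If $x=0$, the coefficient of $\tau_1$ in $\nu$ is at most $0$, while $\epsilon_\nu(\tau,0)\leq\epsilon_{\lambda_\sigma}(\tau,0)\leq1$. So the coefficient of $\tau_0$ is exactly $1$, and the step below removes it. Hence no $\tau$ is used twice with $s_0=\hf$, and $\tau_{-1/2}$ does not yet appear in the exponents of $X$.

The pole of the Eisenstein series is therefore simple, and some summand $X'_{m_1}$ of the residue has $D^+X'_{m_1}\not\perp\sigma$. Its parameter $\lambda_X+\tau_{s_0}+\tau_{-s_0}$ is discrete, so it is obtained by replacing $\tau[2x]$ with $\tau[2x+2]$. Thus $\nu$ decreases by $\tau_x+\tau_{-x}$, or by $\tau_0$ if $x=0$. We replace $(X,D)$ by $(X',D^+)$ and repeat. The process ends with a uniform family $X^0$ and a coefficient $D$ such that
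\[
DX^0_{m_1}\not\perp\sigma,\qquad\lambda_\sigma=\lambda_{X^0}^-.
\]
In particular $D$ is full.

The space $\cY^0=\sum_mDX^0_m$ is cuspidal. Otherwise, by Proposition \ref{desc}(2), some $Dr_{\rho_j}\cdots r_{\rho_1}X^0_m$ with $j>0$ is non-zero and cuspidal. By \eqref{ct}, $r_{\rho_j}\cdots r_{\rho_1}X_m^0$ lies in the span of iterated Laurent coefficients of Eisenstein series which start from $m\pi$ and use only a proper subset of the above $\tau$. Proposition \ref{RS}(1) then gives a non-zero coefficient of $m\pi$ of depth larger than $\ell_0$, a contradiction.

\subsection{Spreading the blocks}

Put $n=n(X^0)$. Apply Proposition \ref{disc}(2) repeatedly. Lengthen the longest block first, then the next, until all lengths are large and very far apart. Finally lengthen each block once more. We obtain uniform families $X^0,\dots,X^J$ with
\[
r_{\tau^j_{-s_j}}X^j_m=X_m^{j-1},\qquad s_j\geq1,\qquad n(X^j)=n.
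\]
Put $\cY^j=\sum_mDX^j_m$ and $x_j=s_j-\hf$. By Proposition \ref{desc}(2), $\cY^j$ is negative and $r_{\tau^j_{-x_j}}\cY^j=\cY^{j-1}$.

Choose $\Sigma^0\subset DX^0_{m_1}$ isomorphic to $\sigma$. Then choose successively irreducible $\Sigma^j\subset DX^j_{m_1}$ such that $r_{\tau^j_{-x_j}}\Sigma^j$ contains a copy of $\Sigma^{j-1}$. We have $\lambda_{\Sigma^j}=\lambda^-_{X^j}$.

Proposition \ref{rigid} applies at each step. If $x_j\geq1$, then (a) holds, because shortening all blocks by one preserves freeness. If $x_j=\hf$, then (b) holds. Indeed, a residue at $s_0=1$ consumes the block $\tau[1]$, and no step creates such a block. So $\tau_{-1}$ appears at most once in each exponent of $X^j_m$. We obtain injections
\begin{equation}\label{chain}
\Hom(\Sigma^J,\cY^J)\hookrightarrow\dots\hookrightarrow\Hom(\Sigma^0,\cY^0)\subset\Hom(\sigma,\cA_\cusp(V')).
\end{equation}
They are induced by constant terms. Hence $(\tau^J_{-x_J},\dots,\tau^1_{-x_1})$ is an exponent of $\Sigma^J$, and the last round of lengthening makes $\Sigma^J$ spread.

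\subsection{End of the induction}

Apply Proposition \ref{two} to $X^J$ and $\Sigma^J$. Let $G'$ be the group on which $\cY^J$ lives. Let $\cY'$ be the largest $G'(\A)$-submodule of $\cY^J$ killed by $D^\sharp$. By \eqref{unif},
\[
K=\{u\in X^J\mid Du_m\in\cY'\}
\]
does not depend on $m\neq0$. So every $m\neq0$ gives an embedding $X^J/K\to\cY^J/\cY'$, and this depends linearly on $m$. Since $D^\sharp\Sigma^J\neq0$, the module $X^J/K$ contains a copy of $\Sigma^J$. Thus $M$ embeds in $\Hom(\Sigma^J,\cY^J/\cY')$, and hence in $\Hom(\Sigma^J,\cY^J)$ by semisimplicity. Now \eqref{chain} and the induction hypothesis give $\dim M\leq1$.

\subsection{Symplectic and metaplectic groups}

Let $\dim W=2w$, and let $M\neq0$ be the cuspidal multiplicity space of $\pi$. Choose a place $v$ where $\pi$ and $\psi$ are unramified, and $a\in F^\times$ of odd valuation at $v$. Put $V_r=\la1,-a\ra\oplus\HH^r$ for $\Sp(W)$, and $V_r=\la a\ra\oplus\HH^r$ for $\Mp(W)$. Let $\Theta_r(m)\subset\cA(V_r)$ be the theta lift of $m\pi$. We use three standard facts.
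\begin{itemize}
\item The only $r_\rho\Theta_r(m)$ which can be non-zero is $\Theta_{r-1}(m)$, for $\rho=|\cdot|^{-x_r}$ with $x_r=\hf\dim V_r-1-w$. Moreover $\Theta_r(m)\neq0$ for $m\neq0$ and $r\geq2w$. (These are the Fourier expansion arguments of \cite{Ral84}, which apply in odd characteristic.)
\item $\Theta_r(m)=0$ for $r<w$. Otherwise, by Kudla's theorem \cite[Ch.~3]{MVW87}, the supercuspidal support of $\pi_v$ would contain a twist of the ramified quadratic character attached to $a$.
\item Howe duality holds at every place \cite{Wal90}.
\end{itemize}
By the first two, $\Theta_r(m)$ is negative. By the third, the lift is a linear map $\Theta_r:M\to\Hom(\Sigma_r,\cA_-(V_r))$ for a single irreducible $\Sigma_r$.

Let $r$ be minimal such that $\Theta_r$ is injective. Then $\Theta_{r-1}$ has a non-zero kernel. If $\Theta_{r-1}\neq0$, this contradicts Proposition \ref{rigid}(b) or (c) for $\cY=\sum_m\Theta_r(m)$. So every $\Theta_r(m)$ is cuspidal, and $\dim M\leq1$ by the orthogonal case.

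\subsection{Special orthogonal groups}

If $\dim V$ is odd, then $\rO(V)=\SO(V)\times\mu_2$. If $\dim V\geq4$ is even, induce the cusp forms of $\SO(V)$ to $\rO(V)(\A)$. The result is $\cA_\cusp(V)\oplus(\cA_\cusp(V)\otimes\det_v)$, for any place $v$. Its multiplicities are at most $2$, so the same holds for $\SO(V)$. \qed

\section{Constant terms of isomorphic representations}\label{constant}

In this section we prove Proposition \ref{rigid}. Note that $\tau=\tau^*$ and $\epsilon_{\lambda_\Sigma}(\tau,x)=1$, because $\lambda_\Sigma$ and $\lambda_{\Sigma^-}$ are both discrete. Put $k=\deg\tau$.

\subsection{A local lemma}

In this subsection all representations are local, at an arbitrary place.

\begin{lem}\label{socle}
Let $\tau=\tau^*$ be irreducible and tempered, and let $x>0$. Let $\Sigma$ and $\Sigma^-$ be irreducible, with an embedding $\iota:\Sigma\to\tau_{-x}\rtimes\Sigma^-$.
\begin{enumerate}
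\item The order of the pole of $M(s,\Sigma)$ at $s=x$ is the sum of those of $M(s,\Sigma^-)$ and of $R'(s):\tau_{-x}\times\tau_{-s}\to\tau_{-s}\times\tau_{-x}$.
\item $\Sigma$ determines $\Sigma^-$, and determines $\iota$ up to a scalar.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplicativity of intertwining operators gives
\begin{equation}\label{mult}
\iota\circ M(s,\Sigma)=R'(s)\circ M(s,\Sigma^-)\circ R(s,\tau_{-x})\circ\iota.
\end{equation}
The integral $R=R(x,\tau_{-x})$ converges, since $\tau$ is tempered. The leading term of $R'(s)$ at $s=x$ is a scalar, since $\tau\times\tau$ is irreducible.

Let $J$ be the Jacquet module of $\Sigma$, and let $\bar\iota:J\to\tau_{-x}\otimes\Sigma^-$ be the surjection adjoint to $\iota$. Sections of $\tau_x\rtimes\Sigma$ live on the variety of isotropic $k$-planes. If $Z$ is the base point, consider the $P(Z)$-orbit of planes $Z'\subset Z^\perp$ with $Z'\cap Z=0$. Let $I$ be the space of sections vanishing on the boundary of this orbit. Integration along $U(Z)$ gives a surjection $T:I\to\tau_x\rtimes J$, as in the geometric lemma. This is the same integral that defines $R$, so
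\[
(R\iota f)(1)=(1\rtimes\bar\iota)Tf\in\tau_{-x}\otimes(\tau_x\rtimes\Sigma^-)\qquad(f\in I).
\]
These values fill the whole target. Let $K$ and $K^-$ be the leading terms of $M(s,\Sigma)$ and $M(s,\Sigma^-)$. It follows that $K^-R\iota\neq0$, which proves (1).

By \eqref{mult}, $\iota(Kf(1))$ is now a fixed non-zero multiple of $K^-(1\rtimes\bar\iota)Tf$. For a submodule $Q\subset J$, the image $\bar\iota Q$ is either zero or everything. Hence $\bar\iota Q=0$ if and only if $Kf(1)=0$ for all $f\in T^{-1}(\tau_x\rtimes Q)$. This describes $\ker\bar\iota$ in terms of $\Sigma$ alone, and proves (2).
\end{proof}

\subsection{A pole for the smaller group}

\begin{lem}\label{green}
Under the hypotheses of Proposition \ref{rigid}, $M(s,\Sigma^-)$ has a pole at $s=x$.
\end{lem}

\begin{proof}
In case (a) this is Lemma \ref{pole}. In cases (b) and (c), let $f_s\in\tau_s\rtimes\Sigma^-$. By Lemma \ref{polar}, $\cE(f_s)$ has at most a simple pole at $x$, with negative residue. Let $\varphi\in\Sigma$; in case (b) we allow any negative form with parameter $\lambda_\Sigma$. We claim that
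\begin{equation}\label{MS}
\la\Res_{s=x}\cE(f_s),\varphi\ra=\kappa\int_{\mathbf K}\la f_x(g),c_{\tau_{-x}}(g\varphi)\ra\,dg,\qquad\kappa\neq0,
\end{equation}
where $\mathbf K$ is a good maximal compact subgroup.

Reduction theory divides $[G(V)]$ into pieces indexed by the standard parabolic subgroups $Q$ of the identity component. Each piece is a compact set times a lattice cone, and on it forms of a given level equal their constant terms along $Q$ \cite[I.2]{MW95}. The edges of the cones correspond to isotropic subspaces. Along the edge for dimension $i$, the growth rates of $\cE(f_s)\bar\varphi\,dg$ are the numbers $w(\rho)+w(\rho')$. Here $\rho$ and $\rho'$ are exponents of total degree $i$ of the two factors, and $w$ is the sum of the real parts weighted by the degrees.

Only the entry $\tau_s$ is positive. In both cases, $w(\rho')\leq-kx$ for $i\geq k$, with strict inequality for $i>k$. So all rates are negative near $s=x$, except possibly when $i=k$ and $\rho=(\tau_s)$. There the rate is at most $k(\Re s-x)$. Thus $\int\cE(f_s)\bar\varphi$ converges for $\Re s<x$ near $x$. It vanishes, since the Hecke eigenvalues of the two forms differ.

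Separate the contribution of the term $f_s$ on the pieces whose flag begins with a $k$-plane. What remains converges uniformly on a small circle around $x$, and its residue is the left side of \eqref{MS}. The separated part is a geometric series in the degree on $\GL_k$. Its residue is a non-zero multiple of the integral on the right side. This proves \eqref{MS}.

Taking $\varphi\in\Sigma$, we see that the space $\mathcal R$ of residues is non-zero. In case (b), taking $\varphi\in\mathcal R$ gives $r_{\tau_{-x}}\mathcal R\neq0$. In case (c), $\mathcal R$ is not cuspidal, and its exponents begin with $\tau_{-x}$ or $\tau_{-x+1}$. The latter would give a negative representation with $\epsilon(\tau,x-1)<0$. So again $r_{\tau_{-x}}\mathcal R\neq0$. Since $r_{\tau_{-x}}\Sigma^-=0$, the lemma follows from \eqref{ct}.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}

Let $\alpha\in\Hom(\Sigma,\cY)$. The map $c_{\tau_{-x}}\circ\alpha$ takes values in the semisimple module $\tau_{-x}\otimes r_{\tau_{-x}}\cY$. By Lemma \ref{socle}(2) at all places, it equals $(1\otimes\alpha^-)\circ\bar\iota$ for a unique $\alpha^-\in\Hom(\Sigma^-,r_{\tau_{-x}}\cY)$.

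Put $j=1$ if $x=\hf$, and $j=0$ otherwise. Consider \eqref{mult} globally. The operator $R'(s)$ is holomorphic and unitary at $s=x$. The Euler product of $R(s,\tau_{-x})$ outside $S$ is
\[
L^S(s+x,\tau\times\tau^\vee)/L^S(s+x+1,\tau\times\tau^\vee),
\]
which has a pole of order exactly $j$ there. By Lemmas \ref{socle}(1) and \ref{green}, $M(s,\Sigma)$ has a pole of order at least $j+1$ at $x$. This is a property of the abstract representation $\Sigma$.

Suppose that $\alpha\neq0$ and $\alpha^-=0$. Then this pole is not cancelled in \eqref{ct} for the Eisenstein series induced from $\tau_s\otimes\alpha(\Sigma)$. By Lemma \ref{polar}, the leading coefficient of that series is a non-zero negative form. Its parameter $\lambda_\Sigma+\tau_x+\tau_{-x}$ has $\epsilon(\tau,x)=2$, which contradicts Proposition \ref{disc}. \qed

\section{Bessel periods and the doubling method}\label{doubling}

In this section we prove Proposition \ref{RS}.

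\subsection{Unfolding}

Put $l=\ell+k$, and renumber the vectors defining $D^+$ as $y_1,\dots,y_l,y_{l+1}=e$. The series $\cE(f_s)$ is a sum over isotropic $k$-planes $Z$, which we group into orbits of $U_lG(V')$. Everything converges for $\Re s\gg0$, since $\phi\in\sigma$ has compact support. For $y$ isotropic and $z\perp y$, write $y\wedge z$ for the associated Eichler transformation. It lies in $U_l$ if $y\in Y_i$ and $z\in Y_i^\perp$ for some $i\leq l$.

Let $j\leq k$ be maximal such that $y_1,\dots,y_j$ define independent linear forms on $Z$.

Suppose that $0<j<k$. After translating $Z$, we may assume $y_{j+1}\perp Z$. The group $Y_j\wedge(Z\cap Y_j^\perp)$ lies in the kernel of $\psi_l$. It maps onto a proper unipotent radical of $\GL(Z)$ and trivially to $G(V_Z)$. So the orbit contributes zero, since $\tau$ is cuspidal.

Suppose that $j=0$. The orbit contributes zero if $\psi_l$ is non-trivial on $U_l\cap U(Z)$. If $Y_i\perp Z$ but $y_{i+1}\not\perp Z$, this is so because of $y_i\wedge Z$. So assume $Z\perp Y_l$ and $Z\perp e$. If $Z\cap Y_l\neq0$, take $z\in Z\cap(y_i+Y_{i-1})$ with $i$ maximal. Then $y_{i+1}\notin Z+Y_i$, and $\psi_l$ is non-trivial on $z\wedge(Z+Y_i)^\perp$. In the remaining case, $Z$ is conjugate into $V'$, and the contribution vanishes since $\phi$ is cuspidal.

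Only the open orbit $j=k$ remains. Inducing from the stabilizer of the plane dual to $Y_k$, we get
\begin{equation}\label{unfold}
\la D^+\cE(f_s),\phi\ra=\int_{U(Y_k)(\A)}(\mathcal W\otimes b)(f_s(u))\,\psi_l(u)^{-1}\,du.
\end{equation}
Here $\mathcal W$ is the Whittaker functional of $\tau$, and $b(\varphi)=\la D\varphi,\phi\ra$. This proves (1).

\subsection{The unramified computation}

In this subsection we work at a place where all data are unramified, and $E$ may be split. We return to the numbering $y_1,\dots,y_\ell,e$ in $V$, and put $V^+=Ey_0\oplus V\oplus Ey_0^*$. Let $L\subset V$ be the standard self-dual lattice, and let $q$ be the order of the residue field of $F$.

Let $u^0$ be a spherical Hecke eigenvector with parameter $\lambda$ in a representation $X$. Let $b$ be a $(U_\ell,\psi_\ell)$-equivariant linear form on $X$, of moderate growth. Assume that $b$ is spherical for $G(V')$, and that the Hecke algebra of $G(V')$ acts through $b$ with parameter $\lambda'$. Let $\chi$ be a unitary unramified character of $\GL(Ey_0^*)$, and let $f^0_s\in\chi_s\rtimes X$ be the spherical section with $f^0_s(1)=u^0$.

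\begin{lem}\label{unr}
For $\Re s\gg0$,
\[
\int_{U(Ey_0)}b(f^0_s(u))\psi_{\ell+1}(u)^{-1}du=\eta(s)\frac{L(s+\hf,\chi\times\lambda'^\vee)}{L(s+1,\chi\times\lambda^\vee)}\,b(u^0),
\]
where $\eta$ is a product of boundedly many factors $(1-\alpha q^{-2s-j})^{\pm1}$ with $|\alpha|=1$ and $j\geq1$.
\end{lem}

\begin{proof}
For an injective linear map $g$ between spaces with lattices, let $I(g)$ be the fractional ideal generated by its maximal minors. For an unramified character $\mu$ of $E^\times$, put
\begin{align*}
\Phi^V_\mu(h)&=\mu\bigl(I(v\mapsto(hv,v))\bigr)^{-1}&&(h\in G(V)),\\
\Psi_\mu(g)&=\mu\bigl(I(ty_0^*+v\mapsto(g^{-1}(ty_0^*+v),v))\bigr)^{-1}&&(g\in G(V^+)).
\end{align*}
The first is the spherical section of the doubling method. Put $\rho_V=\hf\dim V$ in the unitary case and $\rho_V=\hf(\dim V-1)$ otherwise. The unramified doubling formula (\cite[Proposition 3]{LR05}; see \cite{Kak} for function fields) is
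\begin{equation}\label{dbl}
\int_{G(V)}\Phi^V_{\chi_{s+\rho_V}}(h)\,hu^0\,dh=\frac{L(s+\hf,\chi\times\lambda^\vee)}{d_V(s)}\,u^0,
\end{equation}
where $d_V$ has the shape allowed for $\eta$.

Take $\mu=\chi_{s+1/2+\rho_V}$. Then $g\mapsto\int\Psi_\mu(h^{-1}g)\,hu^0\,dh$ is a spherical section of $\chi_s\rtimes X$. By \eqref{dbl}, it equals $L(s+1,\chi\times\lambda^\vee)d_V(s+\hf)^{-1}f_s^0$. We claim that
\begin{equation}\label{basic}
\int_{U(Ey_0)}\Psi_\mu(h^{-1}u)\psi_{\ell+1}(u)^{-1}du=\kappa\cdot1_{hL}(y_1)\,\Phi^V_{\mu|\cdot|^{-1}}(h).
\end{equation}

Write $u^{-1}y_0^*=y_0^*+x+zy_0$. Let $\Gamma\subset V\oplus(-V)$ be the graph $\{(hv,v)\}$. Choose a complementary Lagrangian $\Gamma'$ such that $L\oplus L$ is the sum of its intersections with $\Gamma$ and $\Gamma'$. Let $x'$ be the $\Gamma'$-component of $(x,0)$. The map $x\mapsto x'$ sends $L+hL$ onto the lattice of $\Gamma'$. Column operations show that the ideal defining $\Psi_\mu(h^{-1}u)$ is the ideal defining $\Phi_\mu^V(h)$, multiplied by
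\[
(1,\ x'_i,\ \bar x'_j,\ x'_i\bar x'_j,\ z').
\]
Here $z'$ is a translate of $z$ with $z'+\bar z'=0$. After integration in $z'$, we have a function of $x'$ which is invariant under the lattice and under its automorphisms. Its Fourier transform is supported on $L\cap hL$ and is constant on primitive vectors. The volume of $L+hL$ changes $\mu$ into $\mu|\cdot|^{-1}$. This gives \eqref{basic}.

Put $\beta=\mu(\varpi)$, with $\varpi$ a uniformizer of $F$. Summing the geometric series gives $\kappa=1-\beta^2$ in the orthogonal case. In the unitary case $\kappa=(1-\beta)(1\pm q\beta)$, with the sign $+$ at inert places. So $\kappa$ has the allowed shape.

It remains to compute
\[
\Lambda_\ell=\int_{G(V)}1_{hL}(y_1)\,\Phi^V_{\mu|\cdot|^{-1}}(h)\,b(hu^0)\,dh.
\]
If $\ell=0$, the condition $e\in hL$ says that $hL$ is a $G(V')$-translate of $L$. Since $\mu|\cdot|^{-1}=\chi_{s+\rho_{V'}}$, formula \eqref{dbl} for $V'$ gives $\Lambda_0=L(s+\hf,\chi\times\lambda'^\vee)d_{V'}(s)^{-1}b(u^0)$.

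If $\ell>0$, use the Iwasawa decomposition $hL=uah_1L$ for $P(Y_1)$, with $a\in E^\times$. The condition $y_1\in hL$ says that $a^{-1}$ is integral. On the other hand, equivariance shows that $b$ vanishes on $\operatorname{diag}(a_1,\dots,a_\ell)h_\ell u^0$ unless $|a_1|\leq\dots\leq|a_\ell|$ and $a_\ell e\in h_\ell L$. The last condition implies $|a_\ell|\leq1$. So $a$ is a unit.

Dividing the graph of $uh_1$ by $(y_1,y_1)$ identifies $\Phi^V(uh_1)$ with the function $\Psi(h_1^{-1}u^{-1})$ for the pair $V\supset V_{Y_1}$. By \eqref{basic}, $\Lambda_\ell$ is therefore a factor $\kappa$ times the integral $\Lambda_{\ell-1}$ for $V_{Y_1}$. The lemma follows by induction.
\end{proof}

\subsection{Proof of Proposition \ref{RS}(2)}

At $v\notin S$, write $\tau_v=\chi^1\times\dots\times\chi^k$ and express the Whittaker functional as a Jacquet integral. The local integral in \eqref{unfold} becomes the $k$-fold iterate of the integral in Lemma \ref{unr}. This holds first with separate variables $s_i$ in a cone, and then for $s_i=s$ by analytic continuation.

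The iteration gives the required quotient, together with the factors $L(1,\chi^i/\chi^j)^{-1}$ and $L(2s+1,\chi^i/(\chi^j)^*)^{-1}$ for $i<j$. The former make up the value of the spherical Jacquet integral, so they cancel. The latter, like $\eta$, have an absolutely convergent product over $v$ for $\Re s>0$.

Lemma \ref{unr} holds for every $b$, so we may remove the places outside $S$ one at a time, without any uniqueness theorem. At $v\in S$, take sections with small support in the open cell. The remaining integral is then a non-zero constant. \qed

\section{Computation of the descents}\label{fourier}

In this section we prove Propositions \ref{desc} and \ref{two}. Unless it is a uniform family, $X\subset\cA_-(V)$ is irreducible, and $n=n(X)$.

\subsection{Preliminaries}

Let $\fa=\End_E(V)$, let $\fg$ be its skew-adjoint part, and put $(x,y)=\hf\Tr_F(xy)$. A \emph{pair} $(\fn,f)$ consists of a nilpotent associative subalgebra $\fn\subset\fa$, stable under adjoints, and an element $f\in\fg$ with $(f,\fn^2)=0$. Then $\psi_f(u)=\psi((f,u-1))$ is a character of $U_\fn=G(V)\cap(1+\fn)$. Put
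\[
W_{\fn,f}\varphi(g)=\int_{[U_\fn]}\varphi(ug)\psi_f(u)^{-1}du.
\]
For a real grading $h$ of $V$ compatible with the form, we write $W_{h,f}$ when $\fn=\fa_{h>1}$.

For example, let $h_1$ give the basis of $B$ the weights $2\ell,2\ell-2,\dots,-2\ell$, and $V'$ the weight $0$. Let $f_1\in\fg$ have degree $-2$, with $f_1y_i=y_{i+1}$ and $f_1V'=0$. Then $D=W_{h_1,f_1}$.

\begin{lem}[root exchange]\label{exch}
Let $(\fn_\pm,f)$ be pairs with $(\fn_-+\fn_+)^2\subset\fn_0:=\fn_-\cap\fn_+$. Put $\fx_\pm=(\fg\cap\fn_\pm)/(\fg\cap\fn_0)=U_{\fn_\pm}/U_{\fn_0}$. Suppose that the pairing $(f,[x,y])$ has kernel $0$ in $\fx_-$ and kernel $\fr$ in $\fx_+$. For $t\in\fr^*$, choose $b_t\in\fg$ which is orthogonal to $\fn_0$ and induces $t$, with $b_0=0$. Then
\[
W_{\fn_-,f}\varphi(g)=\sum_{t\in\fr^*}\int_{\fx_-(\A)}W_{\fn_+,f+b_t}\varphi(xg)\psi_f(x)^{-1}dx.
\]
The left side vanishes on a representation if and only if all $W_{\fn_+,f+b_t}$ do. Suppose that a subgroup $G(V'')$ normalizes $\fn_\pm$ and fixes $f$ and $b_t$. Then on $G(V'')(\A)$, the $t$-th term equals $W_{\fn_+,f+b_t}(\mu\varphi)$, where $\mu$ is a finite combination of right translations depending only on the level of $\varphi$.
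\end{lem}

\begin{proof}
Expand $W_{\fn_0,f}\varphi$ along $\fx_+$. The group $\fx_-(F)$ permutes the characters freely, with quotient $\fr^*$. Integration over $[\fx_-]$ gives the formula. The group $\fx_+(F)$ permutes the characters of $[\fx_-]$ transitively. So $W_{\fn_-,f}$ vanishes on a representation exactly when $W_{\fn_0,f}$ does, which gives the second claim.

For $g\in G(V'')(\A)$, replace $xg$ by $gx$. Invariance of $\varphi$ under a compact open subgroup of $U_{\fn_+}(\A)$ then confines $x$ to a compact set independent of $g$.
\end{proof}

Put $n^\flat=n+1$ in the case $\Oo$ with $n$ even, and $n^\flat=n$ otherwise.

\begin{lem}\label{small}
There is a finite Galois extension of $F$ such that the following holds at almost all places $v$ which split in it. If $W_{\fn,f}X\neq0$, there is $y\in\fg(F_v)$ with $y-f\perp\fn$ and $y^{n^\flat}=0$. If $n^\flat=n+1$, then moreover $y^n$ has rank at most one and $\la u,y^nu\ra\in\delta F_v^2$ for all $u$. Here $\delta\in F^\times$ depends only on $V$ and $n$.
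\end{lem}

\begin{proof}
Take $v$ where everything is unramified and $G(V)$ splits. In the orthogonal cases, require also that the central characters of all $\tau^i$ be trivial at $v$. We first show that $X_v$ is a subquotient of a representation induced from a character of a parabolic subgroup $Q$ whose flag has $n^\flat$ steps.

This is clear in the case $(\rU)$. In the orthogonal cases, $\lambda_{X,v}$ is a sum of pairs $\chi[d]+\chi^{-1}[d]$ and of some blocks $1[d]$. Two blocks $1[d]$ and $1[d']$ with $d\equiv d'$ modulo $2$ come from a character of $\GL_{(d+d')/2}$. Since $N_V$ is even, all blocks are used up if $n$ is even. The flag then has $n$ steps, together with a middle line in the case $\Oo$. If $n$ is odd, we are in the case $\Oo$ by Proposition \ref{disc}. One block $1[d]$ with $d$ even remains, and it comes from the trivial character of $\rO_{d+1}$.

The induced representation has non-zero $(U_\fn,\psi_f)$-coinvariants. By localization on the flag variety, $\psi_f$ is trivial on $U_\fn\cap Q'$ for some conjugate $Q'$ of $Q$. The Cayley transform shows that $f\perp\fn\cap\operatorname{Lie}Q'$. So we may take $y$ in the nilradical of $\operatorname{Lie}Q'$. If $n^\flat=n+1$, the form $\la y^{n/2}u,y^{n/2}u'\ra$ factors through the middle line, which gives the last assertion.
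\end{proof}

\subsection{Proof of Proposition \ref{desc}}

If $DX\neq0$, Lemma \ref{small} gives $y=f_1+(\mbox{terms of higher degree})$. Then $y^{2\ell}\neq0$, so $2\ell+1\leq n^\flat$. Now $N_V-N_{V'}$ equals $2\ell+1$, $2\ell+2$ and $2\ell$ in the cases $(\rU)$, $\Oe$ and $\Oo$. Since $n$ is even in the second case, (1) follows. If $D$ is full, then $n^\flat\leq2\ell+2$.

Let $Z\subset V'$ be isotropic of dimension $k$, and let $c_Z$ be the normalized constant term along $P(Z)$. For $0\leq i\leq\ell$, take the nilpotent algebra of the flag with successive steps $y_1,\dots,y_i,Z,y_{i+1},\dots,y_\ell$. Let $\fn_i$ be obtained from it by deleting $\Hom(Ey_{i+1},Z)$ and its adjoint. Then $W_{\fn_\ell,f_1}$ is the constant term of $D\varphi$ along $Z$.

Lemma \ref{exch}, with $\fr=0$, passes from $\fn_i$ to $\fn_{i-1}$. It exchanges $\Hom(Z,Ey_i)$ with $\Hom(Ey_{i+1},Z)$. On reaching $i=0$, expand along $\Hom(Ey_1,Z)$. The trivial character gives $Dc_Z\varphi$.

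In (3), the function being expanded is cuspidal on the mirabolic subgroup of $\GL(Z\oplus Ey_1)$. It is therefore a sum of translates of its Whittaker coefficient, which is a Bessel coefficient of depth $\ell+k$. So it vanishes, and (3) follows.

In (2), a non-trivial character corresponds to an element $f_1+b$ with $(f_1+b)^{2\ell+2}\neq0$. This element is homogeneous of degree $-2$ when $Z$ has weight $2\ell+2$. So its coefficient vanishes by Lemma \ref{small}. Hence $c_ZD\varphi$ is an integral of translates of $Dc_Z\varphi$ over $\Hom(Z,Y_\ell)(\A)$, and the exchanges can be inverted.

The Jacobian of $a\in\GL(Z)$ in this integral is $|\det a|^{-\ell}$. The two normalizations of the constant term differ by $|\det a|^{\ell+1/2}$. Thus
\[
c_ZDX=|\det|^{1/2}\otimes Dc_ZX.
\]
In particular, the cuspidal components of the elements of $DX$ of a given level lie in finite-dimensional spaces. So $DX$ is admissible and consists of automorphic forms.

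It remains to prove negativity. Suppose $Dr_{\rho_j}\cdots r_{\rho_1}X\neq0$. By (1), the constituents of $r_{\rho_j}\cdots r_{\rho_1}X$ have invariant $n(\cdot)\geq n$. But $n(\lambda)$ is the total degree of the constituents of $\lambda$ with real part $0$ or $\hf$. So no $\rho_i$ has real part $-\hf$, and all real parts remain negative after the shift. \qed

\subsection{Two deformations}\label{deform}

From now on $n>0$, and $n$ is odd in the case $(\rU)$ and even otherwise. Let $D$ be full. Let $D'$ be a coefficient on $G(V')$ of depth $\ell'=n-1-\ell$, with data $V'=B'\oplus V''$, $z_1,\dots,z_{\ell'},e'$, $h_2$ and $f_2$. Thus $\ell'$ equals $\ell$, $\ell+1$ and $\ell-1$ in the cases $(\rU)$, $\Oe$ and $\Oo$.

We write $W\approx W'$ if, on $X$, $W$ is an iterated integral of $W'$ as in Lemma \ref{exch}. Then $W$ and $W'$ vanish together on $X$. For a uniform family, if $W'$ gives uniform maps to $\cA(V'')$, so does $W$.

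\subsubsection*{First deformation}
Consider the pairs
\[
\bigl(\fa_{h_1+ch_2>1}+\End_E(V')_{h_2>0},\ f_1+f_2\bigr),\qquad0<c\leq1.
\]
For small $c$ we get $D'D$, and for $c=1$ we get $W_{h_1+h_2,f_1+f_2}$. At a value of $c$ where the algebra changes, Lemma \ref{exch} applies. The spaces $\fx_\pm$ consist of the maps between $B$ and $V'$ of degree $1$, with positive or negative $h_2$-degree.

The kernel of the pairing consists of the maps commuting with $f_1$. These are the maps $V'\to\ker f_1|_B$ and their adjoints, and they have degree at most $-2\ell+2c\ell'$. Therefore
\begin{equation}\label{first}
D'D\approx W_{h_1+h_2,f_1+f_2}\qquad\mbox{if }\ell'\leq\ell.
\end{equation}
If $\ell'=\ell+1$, the kernel is non-zero only at the last change, $c=(2\ell+1)/(2\ell+2)$. There $\fr$ is the line spanned by the root vector $y_1\mapsto z_1$. Let $b\in\fg$ be the opposite root vector $z_1\mapsto y_1$. We get
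\begin{equation}\label{firsteven}
D'D\approx\sum_{\beta\in F}W_\beta,\qquad W_\beta\approx W_{h_1+h_2,f_1+f_2+\beta b},
\end{equation}
where the sum is the Fourier expansion along $\fr$.

\subsubsection*{Second deformation}
Suppose $V=A\oplus V''\oplus A^*$, with $A$ and $A^*$ isotropic of dimension $n$. Let $f\in\fg$ be regular nilpotent on $A$ and $A^*$, and zero on $V''$. Let $h$ be a grading for which $f$ has degree $-2$, with weights $n-1,n-3,\dots,1-n$ on $A$ and $A^*$, and weight $0$ on $V''$. Let $\zeta$ have weights $1,0,-1$ on $A,V'',A^*$.

For $c\gg0$, $W_{h+c\zeta,f}$ is the constant term along $P(A)$ followed by the Whittaker coefficient of $\GL(A)$. Call it $C$. It preserves uniformity.

If $X$ is spread, then $CX\neq0$. Indeed, its constant terms contain a non-zero space of forms on $\GL_n$ whose cuspidal support has real parts differing by more than $2n$. By (F1), all intertwining operators for this support are holomorphic and invertible, and the induced representation is irreducible. So this space contains the convergent Eisenstein series with that support, which are generic.

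\begin{lem}\label{second}
We have $W_{h,f}\approx C$ in the case $(\rU)$, and $W_{h+\zeta,f}\approx C$ in the other cases.
\end{lem}

\begin{proof}
Let $c$ increase from $0$, respectively from $1$. When the algebra changes, Lemma \ref{exch} applies, with $\fx_\pm$ the parts of degree $1$ of positive or negative $\zeta$-degree. The kernel of the pairing centralizes $f$. It thus has $h$-degree at most $0$, and lies in $\fx_+$. We must show that the terms with $t\neq0$ vanish.

If the $t$-th term is non-zero, Lemma \ref{small} gives $y=f+y_{-1}+(\mbox{terms of higher degree})$, where $y_{-1}$ has degree $-1$ and induces $t$. Since $f^n=0$, the term of lowest possible degree in $y^n$ is
\[
q=\sum_{i=0}^{n-1}f^iy_{-1}f^{n-1-i}.
\]
Each $r\in\fr$ is a sum of maps which commute with $f$ and go into $A$ or out of $A^*$. These modules are free over $E[T]/(T^n)$. So $r=\sum_if^{n-1-i}af^i$ for some $a\in\fa$, and $t(r)=(q,a)$.

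If $n^\flat=n$, then $q=0$. Otherwise $q$ has rank at most one, is self-adjoint, commutes with $f$, and has degree $1-2n$. Its image therefore lies in the part of $\ker f$ of weight $\hf-n$. The weights of $\ker f$ are $0$ and $1-n\pm c$, so again $q=0$ for $c\geq1$. Hence $t=0$.
\end{proof}

\subsection{The case $(\rU)$}\label{caseU}

Take $\la e',e'\ra=-\la e,e\ra$ and $f=f_1+f_2$. The $f$-stable spaces generated by $y_1+z_1$ and by $y_1-z_1$ are isotropic, and serve as $A$ and $A^*$, with $h=h_1+h_2$. So $D'D\approx C$, by \eqref{first} and Lemma \ref{second}.

Thus $D'D$ preserves uniformity. If $CX\neq0$, then $V$ contains $\HH^n$, and $DX\neq0$ for every non-zero value of $\la e,e\ra$.

\subsection{The case $\Oe$}\label{caseE}

Let $e'$ be arbitrary, and put $f=f_1+f_2+\beta b$. If $W_\beta X\neq0$, then $f^n=0$ by Lemma \ref{small}. Since $f^{n/2}z_1=e'+\beta e$, this vector must be isotropic. So either no $\beta$ contributes, or only two values $\pm\beta\neq0$ do.

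For such $\beta$, the vector $z_1$ generates an isotropic $f$-stable space $A$ of dimension $n$. For a unique $\gamma\in F$, the vector $y_1+\gamma fz_1$ generates an isotropic complement $A^*$ in $B\oplus B'$. Then $h_1+h_2=h+\zeta$, so $W_{\pm\beta}\approx C$. By \eqref{firsteven}, $D'D$ preserves uniformity for every $e'$.

For a character $\chi$ of $[\mu_2]$, let $p_\chi$ be the projection onto the functions with central character $\chi$. We claim that
\begin{equation}\label{allchi}
CX\neq0\ \Longrightarrow\ p_\chi DX\neq0\quad\mbox{for all $\chi$ and all non-zero values of }\la e,e\ra.
\end{equation}
Take $\la e',e'\ra=-\la e,e\ra$, so that $\beta=\pm1$. The center $\mu_2$ of $G(V')$ commutes with the invertible exchanges that precede the last one, and acts on $\fr$ by scalar multiplication. Its element $-1$ interchanges $W_1$ and $W_{-1}$. It therefore suffices to find $\varphi$ with
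\[
\int_{\mu_2(\A)}\chi(\varepsilon)W_1\varphi(\varepsilon)\,d\varepsilon\neq0.
\]
Start with $W_1\varphi(1)\neq0$, and choose $S$ so that $\mu_2(\A^S)$ fixes $\varphi$ and lies in $\ker\chi$. The linear forms $\varphi\mapsto W_1\varphi(\varepsilon)$, for $\varepsilon\in\mu_2(F_S)$, transform by distinct characters of $\fr(F_S)$. A suitable average of $\varphi$ over $\fr(F_S)$ kills all of them except the one with $\varepsilon=1$. This proves \eqref{allchi}.

\subsection{The case $\Oo$}\label{caseO}

We need a fact about $\Mp_2$, proved by the argument of \cite{GPS80}. For $t\in F^\times$, let $\omega_t^+$ be the tensor product of the local even Weil representations attached to $\psi(t\,\cdot)$. Let $\mathcal J_t$ be the space of smooth genuine functions on $\SL_2(F)\backslash\Mp_2(\A)$ which have the central character of $\omega^+_t$, and whose non-constant Fourier coefficients are supported on finitely many square classes.

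\begin{lem}\label{mp2}
On $\mathcal J_t$, the $t$-th Fourier coefficient is a linear function of the constant term.
\end{lem}

\begin{proof}
Otherwise $\mathcal J_t$ contains an irreducible cuspidal $\xi$ with non-zero $t$-th coefficient. For almost all $v$, all indices of non-zero coefficients have even valuation. So $\xi_v$ has no Whittaker functional with index of odd valuation. It is therefore a proper unramified subquotient of a principal series, and so equals $\omega^+_{t,v}$. In particular, only the square class of $t$ occurs in $\xi$.

At the remaining places, choose vectors whose Whittaker functions are non-zero and compactly supported on the torus. The resulting cusp form agrees on the adelic Borel subgroup with a theta series $\theta_\phi$. Each $\phi_v$ is even, because of the central character. The two functions are equal, since $\mathbb P^1(F)$ is dense in $\mathbb P^1(\A)$. But $\theta_\phi$ generates $\omega_t^+$, which has non-zero constant terms.
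\end{proof}

Take $A,A^*,f,h,\zeta$ as in Sect.~\ref{deform}. Since $n$ is even, the centralizer of $(h,f)$ is $\SL_2\times G(V'')$, and $\zeta$ is a coroot of this $\SL_2$. The part of $\fg$ of $h$-degree $1$ gives the Heisenberg group $H$ of $F^2\otimes V''$. By the Stone--von Neumann theorem,
\[
W_{h,f}\varphi=\sum_i\theta_{\phi_i}\Xi_i\quad\mbox{on }\bigl(H\rtimes(\SL_2\times G(V''))\bigr)(\A).
\]
The $\Xi_i$ are functions on $\Mp_2(\A)\times G(V'')(\A)$, left invariant under rational points. They are genuine, because $\dim V''$ is odd. Put $\Xi_\varphi=\sum_i\phi_i(0)\Xi_i$.

Since $H(\A)$ acts irreducibly on the Schwartz space, each $\Xi_i$ and each $\Mp_2(\A)$-translate of $\Xi_\varphi$ has the form $\Xi_{\mu\varphi}$. Here $\mu$ is a finite combination of translations, which depends on $\varphi$ only through its level.

For small $c>0$, $W_{h+c\zeta,f}\varphi$ agrees with $\Xi_\varphi$ on $N_2\times G(V'')$, where $N_2$ is the upper unipotent subgroup of $\SL_2$. The only change for $0<c\leq1$ is at $c=\hf$, with $\fr=\operatorname{Lie}N_2$. So the $t$-th Fourier coefficient of $\Xi_\varphi$, restricted to $G(V'')$, is
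\begin{equation}\label{coef}
\Xi^t_\varphi\approx W_{h+\zeta,f+b_t}\varphi.
\end{equation}
We take $b_t\in\Hom(A,A^*)$ homogeneous. Let $a_1\in A$ be a vector of highest weight. The formula $t(r)=(q,a)$ in the proof of Lemma \ref{second} shows that $\la a_1,(f+b_t)^na_1\ra$ is a fixed non-zero multiple of $t$. This has two consequences.

First, by Lemma \ref{small}, all $t\neq0$ with $\Xi^t\neq0$ on $X$ lie in one square class of $F_v$, for almost all $v$ split in a fixed extension. By Chebotarev's theorem, they lie in finitely many square classes of $F$.

Second, for $t\neq0$, the vector $a_1$ generates a non-degenerate graded Jordan block $B$ of $f+b_t$, of length $n+1$. Its orthogonal complement $B'$ in $A\oplus A^*$ is a single block of length $n-1$, since $f+b_t$ has rank at least $2n-2$. Thus $(h+\zeta,f+b_t)=(h_1+h_2,f_1+f_2)$, with $\la e',e'\ra=-\la e,e\ra$ and with $\la e,e\ra$ a fixed multiple of $t$. By Witt's theorem, every pair $D,D'$ with $\la e',e'\ra=-\la e,e\ra$ arises in this way. By \eqref{first} and \eqref{coef}, $D'D$ and $\Xi^t$ are related to $W_{h+\zeta,f+b_t}$ by root exchanges. For the single term $t$ these can be inverted by Fourier inversion, so $D'D\approx\Xi^t$.

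Suppose that $CX\neq0$. Then some $\Xi_\varphi$ is non-zero, by \eqref{coef} with $t=0$ and Lemma \ref{second}. A non-zero genuine function cannot be left invariant under both $\SL_2(F)$ and $N_2(\A)$. So $\Xi^t\neq0$ for some $t\neq0$, and
\begin{equation}\label{somee}
CX\neq0\ \Longrightarrow\ DX\neq0\quad\mbox{for some $e$}.
\end{equation}

Now let $X$ be a uniform family, and fix $e$, hence $t$. The diagonal $\mu_2\subset\SL_2\times G(V'')$ is the center of $G(V)$, so it acts on $X$ by a character. Hence there is a unique central character $\chi$ of $G(V'')$ such that $p_\chi\Xi_{u_m}(\cdot,g)$ always has the central character of $\omega_t^+$. These functions lie in $\mathcal J_t$.

By \eqref{coef} with $t=0$ and Lemma \ref{second}, their constant term at any point of $\Mp_2(\A)$ is uniform in $m$, as a form in $g$. These forms have a fixed level and span a finite-dimensional space. By Lemma \ref{mp2}, $m\mapsto p_\chi\Xi^t_{u_m}$ is uniform. Hence so is $m\mapsto p_\chi D'Du_m$.

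\subsection{Proof of Proposition \ref{two}}

We have $C\Sigma\neq0$, since $\Sigma$ is spread. The coefficient $D'$ is full for $\Sigma$.
\begin{itemize}
\item In the case $(\rU)$, take $D^\sharp=D'$ with $\la e',e'\ra=-\la e,e\ra$, and apply Sect.~\ref{caseU} to $X$ and to $\Sigma$.
\item If $\dim V$ is even, \eqref{somee} for $\Sigma$ gives $e'$ with $D'\Sigma\neq0$. Take $D^\sharp=D'$, and apply Sect.~\ref{caseE} to $X$.
\item If $\dim V$ is odd, take $D^\sharp=p_\chi D'$ as in Sect.~\ref{caseO}. Then $D^\sharp\Sigma\neq0$ by \eqref{allchi} for $\Sigma$.
\end{itemize}
This proves Proposition \ref{two}, and with it Theorem \ref{main}. \qed

\end{document}
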